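\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}} \newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}} \newcommand{\C}{{\mathbb C}}
\newcommand{\Oo}{{\mathcal O}} \newcommand{\Nn}{{\mathcal N}}
\newcommand{\gta}{{\mathfrak a}} \newcommand{\gtb}{{\mathfrak b}}
\newcommand{\gtp}{{\mathfrak p}} \newcommand{\gtq}{{\mathfrak q}}
\newcommand{\gtm}{{\mathfrak m}}
\newcommand{\e}{{\mathbf e}} \newcommand{\ol}{\overline}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\qf}{\operatorname{qf}}
\newcommand{\Tor}{\operatorname{Tor}}

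\begin{document}

\title[Pythagoras numbers of arithmetic surfaces]{Sums of squares and Pythagoras numbers\\ of arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pythagoras number of $\Q[x]$ is $5$ (Pourchet), whereas that of $\Z[x]$ is infinite (Choi, Dai, Lam and Reznick). We solve the finiteness problem for $A[x]$ when $A$ is any subring of a number field: the Pythagoras number is infinite exactly when $A$ is an order in a totally real field. For every other integrally closed $A$ we determine the sums of squares of $A[x]$ and show that nine squares suffice. We also prove that every finitely generated ring of dimension $\leq2$ in which some integer $N\geq2$ is invertible has finite Pythagoras number.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s1}

Two questions arise about the sums of squares of a commutative ring $B$. The qualitative one asks which elements are sums of squares, and the quantitative one asks how many squares are needed. The second is measured by the \emph{Pythagoras number} $p(B)$, the least $s$ such that $s$ squares represent each sum of squares of $B$, with $p(B)=+\infty$ if there is no such $s$. This number does not increase under localization or under passage to a quotient. We study it for finitely generated rings of Krull dimension two, that is, for affine \emph{arithmetic surfaces}, and for their localizations.

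\subsection*{Background}
The Pythagoras number of an order in a number field is finite, and is even bounded in terms of the degree \cite{ky}. For arithmetic surfaces there are good bounds once enough denominators are allowed. The first is due to Pourchet.

\begin{thm}[{\cite{p}}]
Let $K$ be a number field. A polynomial of $K[x]$ whose real conjugates are non-negative on $\R$ is a sum of five squares in $K[x]$. Moreover, $p(\Q[x])=5$.
\end{thm}

Benoist \cite{be} has extended the bound $5$ to all fields of transcendence degree one over $\Q$. Fernando, Ruiz and Scheiderer \cite{frs} bounded the number of squares of linear forms needed to represent a positive semidefinite quadratic form over $K[x]$, and deduced bounds for the Pythagoras numbers of affine curves. Scheiderer \cite{sch} proved that a regular local ring of dimension two containing $\frac12$ has finite Pythagoras number if its quotient field has. Without denominators the behaviour is different.

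\begin{thm}[{\cite{cdlr}}]\label{cdlr}
We have $p(\Z[x])=+\infty$, and $p(\kappa[x,y])=+\infty$ for each formally real field $\kappa$.
\end{thm}

The second assertion has been extended to many real surfaces over fields, and it has been conjectured that infinite Pythagoras number is the rule for them (see \cite[Problem 4]{cdlr}, \cite{bgk} and \cite[\S5]{osz}). The first assertion raises the corresponding arithmetic problem: \emph{For which subrings $A$ of a number field is $p(A[x])$ finite, and is $\Z[x]$ typical among arithmetic surfaces?} To our knowledge the answer was unknown even for $\Z[\frac12][x]$. Pourchet's theorem does not control the primes in the denominators, while the proof of Theorem \ref{cdlr} uses that $\Z^s$ has only finitely many vectors of length one.

\subsection*{Main results}
Let $K$ be a number field with ring of integers $\Oo_K$. For any set $S$ of non-zero primes of $\Oo_K$ put
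$$
\Oo_{K,S}:=\{a\in K:\ v_\gtp(a)\geq0\text{ for all }\gtp\notin S\}.
$$
These are all the rings between $\Oo_K$ and $K$. We call $\Oo_{K,S}$ \emph{admissible} if $S\neq\varnothing$ or $K$ is not totally real. For instance, $\Z[\frac1N]$ for $N\geq2$, $\Z_{(p)}$ and $\Z[\sqrt[3]{2}]$ are admissible.

\begin{thm}[Nine squares]\label{nine}
Let $A=\Oo_{K,S}$ be admissible and $f\in A[x]$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $f$ is a sum of squares in $A[x]$.
\item[(ii)] $f$ is a square modulo $2A[x]$, and $\sigma(f)\geq0$ on $\R$ for each embedding $\sigma:K\to\R$.
\item[(iii)] $f$ is a sum of nine squares in $A[x]$.
\end{itemize}
In particular, $p(A[x])\leq9$.
\end{thm}

\begin{thm}[Full characterization]\label{full}
Let $A_0$ be a domain whose quotient field is a number field $K$. If $A_0$ is an order and $K$ is totally real, then $p(A_0[x])=+\infty$. In all other cases $p(A_0[x])\leq6[K:\Q]+10$.
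\end{thm}

The infinite case follows from the argument of \cite{cdlr}, and the new part is the converse. Our next result is an integral counterpart of the bound of \cite{frs}.

\begin{thm}[Linear forms]\label{linear}
Let $A$ be admissible. Each sum of squares of linear forms in $m$ variables over $A[x]$ is a sum of $17m-1$ squares of linear forms over $A[x]$.
\end{thm}

\subsubsection*{The method}
Writing a polynomial of $\Z[x]$ of degree $2d$ as a sum of nine squares amounts to solving $2d+1$ quadratic equations in $9(d+1)$ integers. The units of an admissible ring allow us to make the right-hand sides large, so we can use the circle method. As in Birch's treatment of Waring's problem in number fields \cite{bi1}, the number of summands must not depend on the number of equations. The general results on smooth intersections of quadrics \cite{bi2,rm,kiy} do not cover our system, because it contains forms of rank nine however large $d$ is. We use instead the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{gozz}. For our system its numerical hypothesis reduces to the inequality $|T+T|\geq2|T|-1$ for finite sets $T\subset\Z$.

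\subsection*{Applications: Arithmetic surfaces}
No regularity, reducedness or flatness is assumed in the following statements.

\begin{thm}[Arithmetic surfaces]\label{surf}
Let $A=\Oo_{K,S}$ be admissible and let $B$ be a finitely generated $A$-algebra with $\dim(B\otimes_AK)\leq1$. Then $p(B)<+\infty$.
\end{thm}

A finitely generated ring $B$ of dimension $\leq2$ satisfies $\dim(B\otimes\Q)\leq1$. Taking $A=\Z[\frac1N]$ we obtain:

\begin{cor}\label{invert}
Let $B$ be a finitely generated ring of Krull dimension $\leq2$. Then $p(B[\frac1N])<+\infty$ for each integer $N\geq2$. In particular, the Pythagoras numbers of the local rings of $B$ are bounded by $\max\{p(B[\frac12]),p(B[\frac13])\}$.
\end{cor}

\begin{remarks}
(i) By Theorem \ref{cdlr}, Corollary \ref{invert} fails for $N=1$ and fails in dimension three. Finiteness of the Pythagoras number is not a Zariski local property either: $\operatorname{Spec}(\Z[x])$ is the union of two affine open sets with Pythagoras number $\leq9$.

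(ii) We do not claim that our constants are optimal. We obtain $5\leq p(\Z[\frac1N][x])\leq9$ for $N\geq2$, and the exact value remains open.
\end{remarks}

\subsection*{Structure of the article}
Section \ref{s2} collects the basic tools, including the mean value estimate. In Section \ref{s3} we represent large polynomials by nine squares, and in Section \ref{s4} we deduce Theorem \ref{nine}. Theorems \ref{linear} and \ref{full} are proved in Section \ref{s5}, and Theorem \ref{surf} in Section \ref{s6}. Appendix \ref{a} recalls the examples of unbounded length over totally real orders.

\section{Basic tools}\label{s2}

Put $n:=[K:\Q]$ and $K_\R:=K\otimes_\Q\R$. The subscript $\leq d$ refers to the degree in $x$. If $M,M'$ are additive subgroups of a ring, $MM'$ is the subgroup generated by the products of their elements. We say that $h\in K_\R[x]_{\leq2d}$ is \emph{$d$-definite} if its component at each real embedding of $K$ has degree $2d$ and is positive on $\R$. This is an open condition on the real components of $h$, and it is empty if $K$ has no real embeddings.

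\subsection{Algebraic preliminaries}

\begin{lem}[Six squares]\label{six}
Let $C$ be $\Z_p$ or $\Z/c\Z$, where $p$ is a prime and $c\geq1$. There are linear forms $L_1,\ldots,L_6\in C[X_1,Y_1,X_2,Y_2]$ whose $C$-span contains the four variables and such that
$$
L_1^2+\cdots+L_6^2=2X_1Y_1+2X_2Y_2.
$$
\end{lem}
\begin{proof}
The element $-1$ is a sum of four squares in each $\Z_p$, hence in $\Z/c\Z$. Euler's identity provides a $4\times4$ matrix $H$ over $C$ with $H^tH=-I$. Take $L_1:=X_1+Y_1$, $L_2:=X_2+Y_2$ and $(L_3,\ldots,L_6)^t:=H(X_1,Y_1,X_2,Y_2)^t$.
\end{proof}

Admissibility is used only through the following lemma.

\begin{lem}[Large units]\label{units}
Let $A=\Oo_{K,S}$ be admissible.
\begin{itemize}
\item[(i)] There are $\omega_k\in\Oo_K\cap A^\times$ and real numbers $N_k\to+\infty$ such that $\omega_k/N_k$ converges in $K_\R$ to an element whose real components are non-zero.
\item[(ii)] $A$ is dense in $\prod_\sigma\R$, where $\sigma$ runs over the real embeddings of $K$.
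\end{itemize}
\end{lem}
\begin{proof}
(i) Suppose that $K$ has a complex place $v_0$. By Dirichlet's unit theorem there are $\omega_k\in\Oo_K^\times$ with $\log|\omega_k|_v=k+O(1)$ at all archimedean places $v\neq v_0$. The product formula gives $|\omega_k|_{v_0}=O(1)$. Put $N_k:=\exp(k)$.

Otherwise there is $\gtp\in S$. Let $\pi$ generate a positive power of $\gtp$, so $\pi\in A^\times$, and put $N_k:=|N_{K/\Q}(\pi)|^{k/n}$. By Dirichlet's theorem some $\omega_k\in\pi^k\Oo_K^\times$ satisfies $\log|\omega_k|_v=\log N_k+O(1)$ at all archimedean places. In both cases we pass to a subsequence along which $\omega_k/N_k$ converges.

(ii) As $\Oo_K$ is a lattice in $K_\R$, for $y\in\prod_\sigma\R$ there are $a_k\in\Oo_K$ at bounded distance from $\omega_ky$. Then $a_k/\omega_k\in A$ tends to $y$, as required.
\end{proof}

\subsection{The squaring map}\label{setup}
Until the end of Section \ref{s3} we fix $d\geq0$ and a non-zero fractional ideal $\gta$ of $\Oo_K$. Consider the lattices
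$$
\Lambda:=\gta[x]_{\leq d}\subset\Lambda_\R=K_\R[x]_{\leq d},\qquad\Gamma:=\gta^2[x]_{\leq2d}\subset\Gamma_\R=K_\R[x]_{\leq2d}.
$$
Their ranks are $D:=n(d+1)$ and $E:=2D-n$, and $\Lambda\Lambda=\Gamma$. We choose bases and identify them with $\Z^D$ and $\Z^E$. The map $Q:\Lambda\to\Gamma,\ g\mapsto g^2$ becomes a tuple of $E$ quadratic forms with integer coefficients. We write $|\cdot|$ for the maximum norm. Implied constants may depend on these data, on the weight functions used below, and on an arbitrary $\epsilon>0$.

\begin{lem}[Products of subspaces]\label{prod}
Each real linear subspace $U\subset\Lambda_\R$ satisfies $\codim_{\Gamma_\R}(UU)\leq2\codim_{\Lambda_\R}(U)$.
\end{lem}
\begin{proof}
After complexification, $U$ is a subspace of the product ring $\C[x]^n$. Define the \emph{type} of a non-zero vector $(u_1,\ldots,u_n)$ as $(i,\deg u_i)$, where $i$ is the first index with $u_i\neq0$. By Gaussian elimination, the dimension of a subspace is the number of types that occur in it. Let $T_i$ be the set of those $a$ such that $(i,a)$ occurs in $U$. The product of vectors of types $(i,a)$ and $(i,b)$ has type $(i,a+b)$. Consequently,
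$$
\dim(UU)\geq\sum_{i=1}^n|T_i+T_i|\geq\sum_{i=1}^n(2|T_i|-1)=2\dim(U)-n.
$$
As $E=2D-n$, the statement follows.
\end{proof}

\subsection{Mean value estimates}
For $0\leq D'\leq D$ and $0\leq E'\leq E$ let $\mathfrak d(D',E')$ be the least integer $\mathfrak d$ with the following property. There are a subspace $H\subset\R^D$ of dimension $D'$ and $E'$ linearly independent functionals $\lambda$ on $\R^E$ such that, in suitable linear coordinates of $H$, all the forms $\lambda\circ Q|_H$ involve only the first $\mathfrak d$ coordinates. The next theorem holds for every tuple of $E$ integral quadratic forms in $D$ variables.

\begin{thm}[{\cite[Thm.1.1 \& Cor.2.2]{gozz}}]\label{dec}
Let $J_s(W)$ be the number of solutions $w_1,\ldots,w_{2s}\in\Z^D\cap[0,W]^D$ of
$$
\sum_{i\leq s}w_i=\sum_{i>s}w_i,\qquad\sum_{i\leq s}Q(w_i)=\sum_{i>s}Q(w_i).
$$
Then $J_s(W)\ll_s W^{D+\chi_s+\epsilon}$, where
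$$
\chi_s:=\max_{D',E'}\big\{(s-1)(2D'-\mathfrak d(D',E'))-2(E-E')\big\}.
$$
\end{thm}

\begin{cor}[Eighth moment]\label{eight}
For $N\geq1$, the number of $(v_1,\ldots,v_8)\in\Lambda^8$ with $|v_i|\leq N$ and $v_1^2+\cdots+v_4^2=v_5^2+\cdots+v_8^2$ is $O(N^{8D-2E+\epsilon})$.
\end{cor}
\begin{proof}
Fix $D',E'$ and choose data that realize $\mathfrak d:=\mathfrak d(D',E')$. Setting the first $\mathfrak d$ coordinates of $H$ equal to zero gives a subspace $U$ of dimension $D'-\mathfrak d$ on which the forms $\lambda\circ Q$ vanish. By polarization the $E'$ functionals vanish on $UU$. Lemma \ref{prod} yields $E'\leq2(D-D'+\mathfrak d)$, so
$$
4(2D'-\mathfrak d)-2(E-E')\leq4D'+4D-2E\leq8D-2E.
$$
Thus, $J_5(W)\ll W^{9D-2E+\epsilon}$.

Let $\psi_s:=\sum_{i\leq s}X_i^2-\sum_{i>s}X_i^2$ on $\Q^{2s}$. The vector $\mathbf 1:=(1,\ldots,1)$ is isotropic for $\psi_5$, so it lies in a hyperbolic plane. By Witt cancellation the orthogonal complement of this plane is isometric to $\psi_4$. Clearing denominators, we find an integer $c\geq1$ and an integral $10\times8$ matrix $T$, whose columns are $\psi_5$-orthogonal to $\mathbf 1$, such that $(v,t)\mapsto Tv+t\mathbf 1$ is injective and
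$$
\psi_5(Tv+t\mathbf 1)=c^2\psi_4(v).
$$
This polynomial identity also holds for entries in $K[x]$. Let $C$ be a large constant. Each solution $(v_i)$ as in the statement and each $t\in\Z^D\cap[CN,2CN]^D$ give a solution $w_j:=\sum_iT_{ji}v_i+t$ counted by $J_5(3CN)$, and different choices give different solutions. The number of $(v_i)$ is therefore $\ll N^{-D}J_5(3CN)\ll N^{8D-2E+\epsilon}$, as required.
\end{proof}

\section{Representation of large polynomials}\label{s3}

The goal of this section is the following result, valid for every number field.

\begin{thm}[Large polynomials]\label{large}
Let $F_k\in Q(\Lambda)+2\Gamma$ and let $N_k\to+\infty$ be real numbers. Suppose that $F_k/N_k^2$ converges to a $d$-definite $F_\infty\in\Gamma_\R$. Then $F_k$ is a sum of nine squares of elements of $\Lambda$ for all large $k$.
\end{thm}

\subsection{Local solutions}
Put $\Phi(g_1,\ldots,g_9):=g_1^2+\cdots+g_9^2$, so $d\Phi_g(h)=2\sum_ig_ih_i$. Write $\Lambda_p:=\Lambda\otimes\Z_p$ and $\Gamma_p:=\Gamma\otimes\Z_p$.

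\begin{lem}\label{local}
We have:
\begin{itemize}
\item[(i)] There is $\xi\in\Lambda_\R^9$ such that $\Phi(\xi)=F_\infty$ and $d\Phi_\xi$ is surjective.
\item[(ii)] For each prime $p$ and each $F\in Q(\Lambda)+2\Gamma$ there is $g\in\Lambda_p^9$ such that $\Phi(g)=F$ and $d\Phi_g(\Lambda_p^9)\supset2\Gamma_p$.
\end{itemize}
\end{lem}
\begin{proof}
(i) We work at each archimedean place separately. For small $\delta>0$ we have $F_\infty-\delta^2(1+x^{2d})=u^2+v^2$ with $\deg u,\deg v\leq d$. At a real place this holds because the left-hand side is non-negative. At a complex place we factor it as $(u+iv)(u-iv)$. Take $\xi:=(\delta,\delta x^d,u,v,0,\ldots,0)$. Its first two entries make the differential surjective.

(ii) Write $F=g_0^2+2h$, and let $a$ generate $\gta\otimes\Z_p$ over $\Oo_K\otimes\Z_p$. With the forms of Lemma \ref{six} define the affine map
$$
\psi:\Lambda_p^2\to\Lambda_p^9,\quad(y_1,y_2)\mapsto\big((L_i(a,y_1,ax^d,y_2))_{i\leq6},g_0,0,0\big).
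$$
Then $\Phi(\psi(y_1,y_2))=g_0^2+2a(y_1+x^dy_2)$, and the linear part of this expression maps $\Lambda_p^2$ onto $2\Gamma_p$. This gives a solution $g$, and the chain rule gives the assertion on $d\Phi_g$.
\end{proof}

\subsection{Exponential sums}
Write $\e(t):=\exp(2\pi it)$. For a smooth compactly supported function $w:\R^D\to\R$ and $N\geq1$ put
$$
\Theta_w(\alpha):=\sum_{v\in\Z^D}w(v/N)\,\e(\alpha\cdot Q(v)),\qquad I_w(\gamma):=\int_{\R^D}w(t)\,\e(\gamma\cdot Q(t))\,dt,
$$
where $\alpha\in(\R/\Z)^E$ and $\gamma\in\R^E$. If $\rho\in(\Q/\Z)^E$ has order $q=q(\rho)$, put
$$
G(\rho):=q^{-D}\sum_{v\bmod q}\e(\rho\cdot Q(v)).
$$
Orthogonality and Corollary \ref{eight} give
\begin{equation}\label{mean}
\int_{(\R/\Z)^E}|\Theta_w(\alpha)|^8\,d\alpha\ll N^{8D-2E+\epsilon}.
\end{equation}
If $1\leq P\leq N$, $q(\rho)\leq P$ and $|\gamma|\leq P$, then
\begin{equation}\label{approx}
\Theta_w(\rho+\gamma/N^2)=N^DG(\rho)I_w(\gamma)+O(N^{D-1}P^2).
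\end{equation}
Indeed, each residue class modulo $q$ contributes a Riemann sum of mesh $q/N$ for the function $w(t)\e(\gamma\cdot Q(t))$, whose gradient is $O(P)$. Let $\mathfrak M(P)$ be the set of all points $\rho+\gamma/N^2$ with $q(\rho)\leq P$ and $|\gamma|\leq P$. At most $P^{E+1}$ points $\rho$ occur, and their mutual distances are $\geq P^{-2}$.

\begin{lem}[Minor arcs]\label{weyl}
Let $0<\theta<1$ and $\eta:=\theta/(4E)$. If $N$ is large, then $|\Theta_w(\alpha)|\leq N^{D-\eta}$ for all $\alpha\notin\mathfrak M(N^\theta)$.
\end{lem}
\begin{proof}
As $Q(\Lambda)$ spans $\Gamma_\R$, we can fix primitive vectors $u_1,\ldots,u_E\in\Lambda$ such that the $Q(u_j)$ are linearly independent. Suppose $|\Theta_w(\alpha)|>N^{D-\eta}$, lift $\alpha$ to $\R^E$, and put $\alpha_j:=\alpha\cdot Q(u_j)$.

Only $O(N^{D-1})$ of the lines $v+\Z u_j$ contribute to $\Theta_w$, so one of them contributes $\gg N^{1-\eta}$ in absolute value. By partial summation there are $\beta\in\R$ and an interval of length $O(N)$ over which
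$$
\Big|\sum_t\e(\alpha_jt^2+\beta t)\Big|\gg N^{1-\eta}.
$$
Dirichlet's approximation theorem gives coprime $a_j,q_j$ with $1\leq q_j\leq N^{2-3\eta}$ and $|q_j\alpha_j-a_j|\leq N^{3\eta-2}$. By Weyl's inequality \cite[Lem.2.4]{v} the sum above is $\ll N^\epsilon(N^2/q_j+N+q_j)^{1/2}$. As $\eta<\frac13$, this forces $q_j\leq N^{3\eta}$ for large $N$.

Define $\rho\in\Q^E$ by the equations $\rho\cdot Q(u_j)=a_j/q_j$. Then $q(\rho)\ll N^{3E\eta}$ and $|\alpha-\rho|\ll N^{3\eta-2}$. Hence $\alpha\in\mathfrak M(N^\theta)$ for large $N$, as required.
\end{proof}

\begin{lem}[Singular series]\label{series}
We have $\sum_\rho|G(\rho)|^9<+\infty$. Moreover, there is $c_0>0$ such that
$$
\mathfrak S(F):=\sum_{\rho\in(\Q/\Z)^E}G(\rho)^9\,\e(-\rho\cdot F)\geq c_0\quad\text{for all }F\in Q(\Lambda)+2\Gamma.
$$
\end{lem}
\begin{proof}
We first bound a single term. Let $t$ be the index in $\Lambda$ of the subgroup of those $h$ such that $2\rho\cdot(hv)=0$ in $\Q/\Z$ for all $v\in\Lambda$. Expanding $|G(\rho)|^2$ and using $(v+h)^2-v^2=2hv+h^2$ gives $|G(\rho)|^2\leq1/t$. The functional $2t\rho$ vanishes on $\Lambda\Lambda=\Gamma$, so $q(\rho)$ divides $2t$. Thus,
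\begin{equation}\label{gauss}
|G(\rho)|^2\leq2/q(\rho).
\end{equation}

We claim: \emph{$\sum_{q(\rho)\leq P}|G(\rho)|^8\ll P^\epsilon$ for $P\geq2$.}

Fix a non-zero weight $w\geq0$ and $0<c\leq1$ such that $|I_w(\gamma)|\geq c$ for $|\gamma|\leq c$. Take $N:=P^{E+3}$. For $q(\rho)\leq P$ the boxes $\rho+N^{-2}[-c,c]^E$ are disjoint. On the box centred at $\rho$ we have by \eqref{approx}
$$
|G(\rho)|^8\ll N^{-8D}|\Theta_w(\alpha)|^8+(P^2/N)^8.
$$
We average over each box, sum over $\rho$ and apply \eqref{mean}. The result is $\ll N^\epsilon+P^{-7(E+1)}$, which proves the claim because $\epsilon$ is arbitrary.

By the claim and \eqref{gauss}, the terms with $P/2<q(\rho)\leq P$ contribute $O(P^{\epsilon-1/2})$ to $\sum_\rho|G(\rho)|^9$. Hence this series converges.

By the Chinese remainder theorem, $\mathfrak S(F)=\prod_p\sigma_p(F)$, where $\sigma_p(F)$ is the subseries over those $\rho$ whose order is a power of $p$. By orthogonality,
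$$
\sigma_p(F)=\lim_{j\to\infty}p^{-j(9D-E)}\,\#\{g\in(\Lambda/p^j\Lambda)^9:\ \Phi(g)\equiv F\bmod p^j\Gamma\}.
$$
Absolute convergence provides $p_0$, independent of $F$, with $\prod_{p>p_0}\sigma_p(F)\geq\frac12$. For $p\leq p_0$ take the solution $g$ of Lemma \ref{local}(ii). Some $E\times E$ minor of $d\Phi_g$ divides $2^E$ in $\Z_p$, so it has valuation $\leq E$. Change the $9D-E$ coordinates of $g$ not involved in this minor by arbitrary multiples of $p^{2E+1}$. By Hensel's lemma the remaining $E$ coordinates can be adjusted so that $\Phi=F$ still holds. Therefore $\sigma_p(F)\geq p^{-(2E+1)(9D-E)}$, a bound independent of $F$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{large}}
Let $\xi$ be as in Lemma \ref{local}(i). Choose weights $w_i\geq0$ with $w_i(\xi_i)>0$ such that $\Phi$ is a submersion on the product of their supports. The direct image under $\Phi$ of the measure $\prod_iw_i(t_i)\,dt_i$ has a smooth compactly supported density $\varphi$, obtained by integration along the fibres. We have $\varphi(F_\infty)>0$ and
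\begin{equation}\label{fourier}
\prod_{i=1}^9I_{w_i}(\gamma)=\int_{\R^E}\varphi(y)\,\e(\gamma\cdot y)\,dy.
\end{equation}

Put $N:=N_k$ and $P:=N^{1/(2E+4)}$. It is enough to prove the positivity of
$$
r_k:=\sum_{\substack{g\in\Lambda^9\\ \Phi(g)=F_k}}\prod_{i=1}^9w_i(g_i/N)=\int_{(\R/\Z)^E}\prod_{i=1}^9\Theta_{w_i}(\alpha)\,\e(-\alpha\cdot F_k)\,d\alpha.
$$
Outside $\mathfrak M(P)$ we apply Lemma \ref{weyl} to one factor, and H\"older's inequality and \eqref{mean} to the other eight. That part of the integral is $O(N^{9D-2E-\eta+\epsilon})=o(N^{9D-2E})$.

For large $k$ the boxes of $\mathfrak M(P)$ are disjoint and have total measure $O(P^{2E+1}N^{-2E})$. Replacing each $\Theta_{w_i}$ there by the main term of \eqref{approx} produces an error $O(N^{9D-2E-1}P^{2E+3})=o(N^{9D-2E})$. Consequently,
$$
\frac{r_k}{N^{9D-2E}}=\Big(\sum_{q(\rho)\leq P}G(\rho)^9\,\e(-\rho\cdot F_k)\Big)\int_{|\gamma|\leq P}\prod_{i=1}^9I_{w_i}(\gamma)\,\e\Big(-\gamma\cdot\frac{F_k}{N^2}\Big)d\gamma+o(1).
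$$
By Lemma \ref{series} the first factor is bounded and equals $\mathfrak S(F_k)+o(1)$. By \eqref{fourier} and Fourier inversion the second equals $\varphi(F_k/N^2)+o(1)=\varphi(F_\infty)+o(1)$. We conclude $r_k/N^{9D-2E}\geq c_0\varphi(F_\infty)+o(1)$, so $r_k>0$ for large $k$, as required.\qed

\section{Proof of Theorem \ref{nine}}\label{s4}

We begin with definite polynomials. Fractional ideals are allowed because they appear when square factors are removed.

\begin{lem}[Definite polynomials]\label{def}
Let $A=\Oo_{K,S}$ be admissible and let $\gtb$ be a non-zero fractional ideal of $A$. Let $h=g^2+2h'$ with $g\in\gtb[x]_{\leq d}$ and $h'\in\gtb^2[x]_{\leq2d}$. If $h$ is $d$-definite, it is a sum of nine squares of elements of $\gtb[x]_{\leq d}$.
\end{lem}
\begin{proof}
Choose a non-zero finitely generated $\Oo_K$-submodule $\gta\subset\gtb$ so large that $g\in\gta[x]$ and $h'\in\gta^2[x]$. Let $\omega_k,N_k$ be as in Lemma \ref{units}. Then $F_k:=\omega_k^2h$ belongs to $Q(\Lambda)+2\Gamma$, and $F_k/N_k^2$ has a $d$-definite limit. By Theorem \ref{large}, $\omega_k^2h$ is a sum of nine squares of elements of $\gta[x]_{\leq d}$ for some $k$. As $\omega_k$ is a unit of $A$, we can divide these elements by $\omega_k$.
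\end{proof}

\begin{proof}[Proof of Theorem \ref{nine}]
The implications (iii) $\Rightarrow$ (i) $\Rightarrow$ (ii) are clear. Assume (ii) and $f\neq0$. Write $f=b^2h$ in $K[x]$ with $h$ square-free, and put $d:=\lceil\frac12\deg h\rceil$. Each real conjugate of $h$ is non-negative and has only simple roots, so $h$ is $d$-definite.

Let $\gtb$ be the inverse of the fractional ideal of $A$ generated by the coefficients of $b$. Then $b\,\gtb[x]\subset A[x]$, and $h\in\gtb^2[x]$ by Gauss's lemma. Multiplying $b$ by an element of $K^\times$ and dividing $h$ by its square, we may assume that $\gtb$ has valuation zero at the primes of $A$ above $2$. This identifies both $\gtb/2\gtb$ and $\gtb^2/2\gtb^2$ with $A/2A$.

We claim: \emph{$h$ is the square of a polynomial of degree $\leq d$ in $(A/2A)[x]$.}

The ring $A/2A$ is a finite, possibly empty, product of rings $C=\kappa[\pi]/(\pi^e)$, where $\kappa$ is a finite field of characteristic $2$. The squares of $C[x]$ form the $\kappa$-span of the monomials $\pi^ix^j$ with $i,j$ even. The span of the other monomials is stable under multiplication by squares. Write $h=h_0+h_1$ according to this decomposition. As $b^2h=f$ is a square in $C[x]$, we get $b^2h_1=0$. Some coefficient of $b$ is a unit of $C$, so $b$ is not a zero divisor and $h_1=0$. Taking square roots term by term proves the claim.

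Lifting the square root gives $h=g^2+2h'$ as in Lemma \ref{def}. Thus $h=\sum_{i=1}^9g_i^2$ with $g_i\in\gtb[x]$, and $f=\sum_{i=1}^9(bg_i)^2$ with $bg_i\in A[x]$, as required.
\end{proof}

\begin{remark}
The same argument gives information about $\Z[x]$. If $f\in\Z[x]$ is non-negative on $\R$, then $N^2f$ is a sum of nine squares in $\Z[x]$ for every large even $N$. For $f\neq0$, take $b$ primitive and apply Theorem \ref{large} to $F_k:=(2k)^2h$.
\end{remark}

\section{Proofs of Theorems \ref{linear} and \ref{full}}\label{s5}

For linear forms, and over non-normal rings, the lattice of available summands need not have the shape $\gtb[x]_{\leq d}$. We first spend a bounded number of squares to move into a sublattice of simple shape.

\subsection{Erasure of congruence conditions}
In this subsection $A=\Oo_{K,S}$ need not be admissible. Let $\Nn$ be a torsion-free $A$-module of finite rank. We assume that $\Nn[x]$ is a submodule of a commutative $A[x]$-algebra, in which products are taken. Let $e_1,\ldots,e_r\in(\Nn\otimes_AK)[x]$ be linearly independent over $K[x]$, let $d_1,\ldots,d_r\geq0$, and put
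\begin{equation}\label{VM}
V:=\bigoplus_{i=1}^rK[x]_{\leq d_i}\,e_i,\qquad M:=V\cap\Nn[x].
\end{equation}

The next lemma is a special case of Kronecker's classification of matrix pencils.

\begin{lem}[Chains]\label{chains}
Let $U$ be a vector space over a field and let $W'\subset W$ be finite dimensional subspaces of $U[x]$ with $xW'\subset W$. Put $t:=\dim(W/W')$. Then $W$ is spanned by $t$ chains $b,xb,\ldots,x^kb$ in which every term but the last lies in $W'$.
\end{lem}
\begin{proof}
We use induction on $\dim W$, the case $W=0$ being trivial. If $W\neq0$, then $W'\neq W$, because $x$ raises degrees. Put $W'':=\{v\in W':\ xv\in W'\}$ and $t':=\dim(W'/W'')$. By induction $W'$ is spanned by $t'$ chains. If we prolong each by one term, they span $W'+xW'$. Multiplication by $x$ identifies $W'/W''$ with $(W'+xW')/W'$, so $W'+xW'$ has codimension $t-t'$ in $W$. We add $t-t'$ chains with a single term each.
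\end{proof}

\begin{lem}[Erasure of congruences]\label{cong}
Let $F$ be a sum of squares of elements of $M$ and let $c\geq1$ be an integer. There are $\lambda_1,\ldots,\lambda_{6r+1}\in M$ such that
$$
F-\sum_i\lambda_i^2\in cMM\qquad\text{and}\qquad M\subset\sum_iA[x]\lambda_i+c\,\Nn[x].
$$
Both properties persist if the $\lambda_i$ are changed by elements of $cM$.
\end{lem}
\begin{proof}
We claim: \emph{There are $u_1,\ldots,u_{2r}\in M$ such that}
\begin{equation}\label{gen}
MM=\sum_iu_iM+cMM\qquad\text{and}\qquad A[x]M=\sum_iA[x]u_i+cA[x]M.
\end{equation}

Define $M'$ as in \eqref{VM} with $d_i-1$ in place of $d_i$, so $xM'\subset M$. Let $\gtp$ be a prime of $A$ that contains $c$. The modules $\Nn[x]/M$ and $M/M'$ are torsion-free, hence flat, and the second has rank $r$. We thus have inclusions
$$
W':=M'/\gtp M'\ \subset\ W:=M/\gtp M\ \subset\ (\Nn/\gtp\Nn)[x].
$$
The reduction modulo $\gtp$ of a torsion-free module has dimension at most its rank. Hence $W$ is finite dimensional and $\dim(W/W')\leq r$. By Lemma \ref{chains}, $W$ is spanned by at most $r$ chains. By the Chinese remainder theorem we find $u_1,\ldots,u_{2r}\in M$ whose classes include the first and last terms of these chains, for all such $\gtp$ simultaneously.

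The product $W\times W\to MM/\gtp MM$ satisfies $(xv)v'=v(xv')$ for $v,v'\in W'$. In a product of two terms of chains we may therefore move the first factor backwards and the second forwards, until one of them reaches an end of its chain. This proves $MM=\sum_iu_iM+\gtp MM$. The natural map $W\to A[x]M/\gtp A[x]M$ commutes with multiplication by $x$ on $W'$, so it sends each chain into the $A[x]$-span of the image of its first term. This proves $A[x]M=\sum_iA[x]u_i+\gtp A[x]M$. Finally, an $A$-module $Y$ with $Y=\gtp Y$ for all primes $\gtp\ni c$ satisfies $Y=cY$. Applying this to the two quotient modules gives \eqref{gen}.

As $F$ is a sum of squares, $F\in\ell^2+2MM$ for some $\ell\in M$. By \eqref{gen} there are $v_i\in M$ with
$$
F\equiv\ell^2+2\sum_{i=1}^{2r}u_iv_i\mod cMM.
$$
Group the $2r$ products in pairs and apply Lemma \ref{six} for $\Z/c\Z$, lifting the forms $L_j$ to $\Z$. Together with $\ell$ we get $6r+1$ elements $\lambda_i\in M$ with the first property. Each $u_j$ lies in $\sum_i\Z\lambda_i+cM$, so the second property follows from \eqref{gen}. The last assertion is clear.
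\end{proof}

\subsection{Linear forms}
We use the following classical fact \cite{dj,frs}: \emph{A quadratic form in $r$ variables over $\R[x]$ that is positive semidefinite for each real value of $x$ is a sum of $2r$ squares of linear forms over $\R[x]$.} We identify the linear forms in $m$ variables over $A[x]$ with $A[x]^m$, and prove Theorem \ref{linear} with a complement needed in Section \ref{s6}.

\begin{thm}\label{linear2}
Let $A$ be admissible, let $\ell_1,\ldots,\ell_t\in A[x]^m$ and let $c_1\geq1$ be an integer. There are $\lambda_1,\ldots,\lambda_{17m-1}\in A[x]^m$ such that $\sum_\nu\ell_\nu^2=\sum_i\lambda_i^2$ and each $\ell_\nu$ belongs to $\sum_iA[x]\lambda_i+c_1A[x]^m$.
\end{thm}
\begin{proof}
Put $F:=\sum_\nu\ell_\nu^2$. We may assume that some $\ell_\nu$ is non-zero. Throughout, $\sigma$ runs over the real embeddings of $K$.

\noindent{\sc Step 1.} \emph{Choice of coordinates.} Let $e_1,\ldots,e_r$ be a basis of the $K[x]$-module generated by the $\ell_\nu$, so $r\leq m$. Write $\ell_\nu=\sum_iC_{\nu i}e_i$ and $d_i:=\max_\nu\deg C_{\nu i}$. We choose the basis so that $\sum_id_i$ is minimal and $d_1\leq\cdots\leq d_r$, and we scale it so that $e_i\in A[x]^m$.

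The matrix $C=(C_{\nu i})$ has a left inverse over $K[x]$, so $\sigma(C)(\tau)$ has rank $r$ for each $\tau\in\R$. The matrix formed by the coefficients of $x^{d_i}$ in the columns $C_i$ also has rank $r$. Otherwise take a linear relation among its columns, with coefficients $a_i$, and let $j$ be the last index with $a_j\neq0$. Replacing $C_j$ by $\sum_{i\leq j}a_ix^{d_j-d_i}C_i$ is a change of basis that lowers $d_j$, a contradiction.

Thus $\sigma(C)(\tau)\operatorname{diag}((1+\tau^{2d_i})^{-1/2})$ extends continuously, with rank $r$, to $\tau\in[-\infty,+\infty]$. Regard $F$ as a quadratic form in the variables $e_1,\ldots,e_r$ and put
$$
\Omega:=\sum_{i=1}^r(1+x^{2d_i})e_i^2.
$$
By compactness there is a rational $\delta>0$ such that each $\sigma(F)-\delta\Omega$ is positive semidefinite for all real values of $x$. It is therefore a sum of $2r$ squares of linear forms over $\R[x]$. Comparing the coefficients of $e_i^2$ shows that these forms lie in $V_\sigma:=\bigoplus_i\R[x]_{\leq d_i}e_i$. By Lemma \ref{units}(i) we can also fix $\omega\in A^\times$ with $\sigma(\omega)^2<\delta$ for all $\sigma$.

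\noindent{\sc Step 2.} \emph{Approximation.} Define $V$ and $M$ by \eqref{VM} with $\Nn:=A^m$. Then $\ell_\nu\in M$, and $M$ is a finitely generated $A$-module containing
$$
M_0:=\bigoplus_iA[x]_{\leq d_i}e_i,\qquad\text{where}\qquad M_0M_0=\bigoplus_{i\leq j}A[x]_{\leq d_i+d_j}e_ie_j.
$$
As $M_0$ spans $V$, there is a positive multiple $c$ of $c_1$ with $cMM\subset2M_0M_0$. Let $\lambda_1,\ldots,\lambda_{6r+1}$ be given by Lemma \ref{cong}. They already satisfy the last assertion of the statement, and
$$
F_1:=F-\sum_{i=1}^{6r+1}\lambda_i^2\in2M_0M_0.
$$
By Lemma \ref{units}(ii), $cM_0$ is dense in $\prod_\sigma V_\sigma$. We change the $\lambda_i$ by elements of $cM_0$ so that the first $2r$ approximate the real forms of Step 1 and the others approximate zero. In this way all $\sigma(F_1)$ can be made as close to $\delta\Omega$ as we wish.

\noindent{\sc Step 3.} \emph{Diagonalization.} Let $T$ be the additive group generated by the squares of the elements of $M_0$. It contains $2M_0M_0$. In an element of $T$ the coefficients of $e_ie_j$, for $i<j$, lie in $2A[x]$, and the coefficient of $e_i^2$ is congruent modulo $2$ to the square of an element of $A[x]_{\leq d_i}$.

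We define $F_2,\ldots,F_r\in T$ recursively. Given $F_i$, write its coefficient of $e_ie_j$, for $j>i$, as $2(a_j+x^{d_i}b_j)$ with $a_j,b_j\in A[x]$, $\deg a_j<d_i\leq d_j$ and $\deg b_j\leq d_j$. Put
$$
F_{i+1}:=F_i-\Big(\omega e_i+\frac1\omega\sum_{j>i}a_je_j\Big)^2-\Big(\omega x^{d_i}e_i+\frac1\omega\sum_{j>i}b_je_j\Big)^2.
$$
Both linear forms belong to $M_0$. This step removes the terms $e_ie_j$ with $j>i$ and does not alter the terms that involve $e_1,\ldots,e_{i-1}$. Hence $F_r=\sum_ih_ie_i^2$ is diagonal.

The coefficients of $F_r$ are polynomial functions over $K$ of those of $F_1$. At $\delta\Omega$ these functions give
$$
h_i=(\delta-\omega^2)(1+x^{2d_i})\quad\text{for }i<r,\qquad h_r=\delta(1+x^{2d_r}).
$$
So each $h_i$ is $d_i$-definite if the approximation in Step 2 is close enough. As $F_r\in T$, Lemma \ref{def} writes each $h_i$ as a sum of nine squares in $A[x]$. Altogether we have used
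$$
(6r+1)+2(r-1)+9r=17r-1\leq17m-1
$$
squares, as required.
\end{proof}

\subsection{Arbitrary subrings of number fields}

\begin{proof}[Proof of Theorem \ref{full}]
For orders in totally real fields see Example \ref{ex}. In the remaining cases $A:=A_0\Oo_K$ is admissible. As $A_0\cap\Oo_K$ is an order, there is an integer $c_1\geq1$ with $c_1\Oo_K\subset A_0$, and then $c_1A\subset A_0$.

Let $f=\sum_\nu\ell_\nu^2\neq0$ with $\ell_\nu\in A_0[x]$. Let $e$ be a greatest common divisor of the $\ell_\nu$ in $K[x]$, scaled so that $e\in c_1A[x]$, and put $d:=\max_\nu\deg(\ell_\nu/e)$. Then $f/e^2$ is $d$-definite. Consider
$$
V:=K[x]_{\leq d}\,e,\qquad M:=V\cap A_0[x]\supset A[x]_{\leq d}\,e.
$$
A $\Q$-basis of $K$ puts these in the form \eqref{VM} over the base ring $\Z$, with $\Nn=A_0$ and $r=n$. As $M$ lies in the finitely generated $A$-module $V\cap A[x]$, there is an integer $c\geq1$ with $cMM\subset2A[x]_{\leq2d}\,e^2$. Lemma \ref{cong} gives $\lambda_1,\ldots,\lambda_{6n+1}\in M$ such that
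$$
f-\sum_i\lambda_i^2=he^2,\qquad h\in2A[x]_{\leq2d}.
$$
By Lemma \ref{units}(ii) we may make the real conjugates of the $\lambda_i$ so small that $h$ is $d$-definite. By Lemma \ref{def}, $he^2$ is a sum of nine squares of elements of $A[x]e\subset A_0[x]$. Thus $f$ is a sum of $6n+10$ squares in $A_0[x]$, as required.
\end{proof}

\section{Applications: Arithmetic surfaces}\label{s6}

Let $A=\Oo_{K,S}$ be admissible and put $R:=A[x]$, an excellent regular domain of dimension $\leq2$. As in \cite{cdlr,frs}, a bound for linear forms bounds the Pythagoras number of a finite algebra: if $B$ is generated by $m$ elements as an $R$-module, then $p(B)\leq17m-1$. To reach all surfaces we weaken finite generation. We say that an $R$-module has \emph{width $\leq m$} if each of its finite subsets lies in a submodule generated by $m$ elements. Lifting generators shows that an extension of modules of widths $\leq m'$ and $\leq m''$ has width $\leq m'+m''$.

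\begin{lem}\label{quasi}
Let $B$ be a finitely generated torsion-free $A$-algebra with $\dim(B\otimes_AK)\leq1$. There is $t\in B$ such that $R\to B,\ x\mapsto t$ is quasi-finite.
\end{lem}
\begin{proof}
By Noether normalization over $K$ there are $t_0\in B$ and an integer $c\geq1$ such that $B[\frac1c]$ is finite over $A[\frac1c][t_0]$. Let $\gtp$ be one of the finitely many primes of $A$ that contain $c$. The minimal primes of $B$ lie over $(0)$, so $\dim(B/\gtp B)\leq1$ by the dimension inequality \cite[Thm.15.5]{m}. Noether normalization and the Chinese remainder theorem give $t_1\in B$ such that $B/\gtp B$ is finite over $(A/\gtp)[t_1]$ for all these $\gtp$.

Choose $\Psi\in A[\frac1c][X,Y]$, monic of positive degree in $Y$, with $\Psi(t_0,t_1)=0$. Let $k>\deg_X\Psi$ and $t:=t_1+ct_0^k$. The leading coefficient in $X$ of $\Psi(X,t-cX^k)$ is a power of $-c$, so $t_0$ is integral over $A[\frac1c][t]$. Thus $B[\frac1c]$ is finite over $R[\frac1c]$. For $\gtp\ni c$ we have $t\equiv t_1\bmod\gtp B$, so $B/\gtp B$ is finite over $R/\gtp R$. Hence all fibres are finite, as required.
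\end{proof}

\begin{lem}\label{width}
A finitely generated quasi-finite $R$-algebra $B$ has finite width.
\end{lem}
\begin{proof}
As a module over itself, $B$ has a finite filtration whose quotients are of the form $B/\mathfrak P$ with $\mathfrak P$ prime. We may therefore assume that $B$ is a domain. Let $R'$ be the image of $R$, let $m:=[\qf(B):\qf(R')]$ be the degree of the extension of quotient fields, and let $Y\subset B$ be a finitely generated $R$-submodule. We distinguish two cases.

\noindent{\sc Case 1.} \emph{$R\to B$ is not injective.} Then $\dim R'\leq1$, and the normalization $R''$ of $R'$ is a Dedekind domain or a field, finite over $R'$. The module $R''Y\subset\qf(B)$ is generated by $m+1$ elements over $R''$. Hence it is generated over $R'$ by $m_1$ elements, with $m_1$ independent of $Y$. Fix a non-zero $a\in R'$ with $aR''\subset R'$. Then $aR''Y\subset Y\subset R''Y$, so $Y$ is generated by $m_1+m_1\operatorname{length}(R'/aR')$ elements.

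\noindent{\sc Case 2.} \emph{$R\subset B$.} Let $\widetilde B$ be the normalization of $B$, which is finite over $B$. The reflexive hull
$$
Y^{**}=\bigcap_{\operatorname{ht}\gtq=1}Y_\gtq\subset\qf(B)
$$
is a finitely generated projective $R$-module of rank $\leq m$, because $R$ is regular of dimension $\leq2$. By quasi-finiteness and the dimension formula \cite[Thm.15.6]{m}, each height one prime of $\widetilde B$ lies over a height one prime of $R$. As $\widetilde B$ is normal, $Y^{**}\subset\widetilde B$. Put
$$
Y_1:=Y^{**}\cap B\supset Y,\qquad Z:=Y^{**}/Y_1\subset\widetilde B/B.
$$
Let $Z_0$ be the sum of all $B$-submodules of $\widetilde B/B$ of finite cardinality. It is finite, because $\widetilde B/B$ is noetherian, and it does not depend on $Y$.

We claim: \emph{Each localization of $Y_1$ at a prime of $R$ is generated by $m+|Z_0|$ elements.}

At primes of height $\leq1$ the module $Y_1$ is free of rank $\leq m$. Let $\gtm$ have height two, so $\kappa:=R/\gtm$ is a finite field. As $Y^{**}$ is projective, the Koszul complex of $R_\gtm$ gives $\Tor_2^R(Y_1,\kappa)=0$ and
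$$
\Tor_1^R(Y_1,\kappa)\cong\Tor_2^R(Z,\kappa)\cong\{z\in Z:\ \gtm z=0\}.
$$
The last set lies in $Z_0$, because $B/\gtm B$ is finite. Comparing ranks in a minimal free resolution of $(Y_1)_\gtm$ proves the claim.

By Forster's theorem \cite{fo}, a finitely generated module over a noetherian ring of dimension $\leq2$ that is locally generated by $\mu$ elements is generated by $\mu+2$ elements. Thus $B$ has width $\leq m+|Z_0|+2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
Let $I\subset B$ be the ideal of $A$-torsion elements. Choose generators $\theta_1,\ldots,\theta_{2k}$ of $I$ and an integer $c\geq1$ with $cI=0$. By Lemmas \ref{quasi} and \ref{width} we can make $B$ an $R$-algebra in such a way that $B/I$ has width $\leq m$ for some $m\geq1$. We prove $p(B)\leq17m+6k$.

Let $f=\sum_\nu h_\nu^2$ with $h_\nu\in B$. There are $b\in B^m$, linear forms $\ell_\nu\in R^m$ and elements $\tau_\nu\in I$ with $h_\nu=\ell_\nu(b)+\tau_\nu$. Apply Theorem \ref{linear2} with $c_1=c$ and put $g_i:=\lambda_i(b)$. Then $\sum_\nu\ell_\nu(b)^2=\sum_ig_i^2$ and $\ell_\nu(b)\in\sum_iBg_i+cB$. As $cI=0$, there are $\tau_i'\in I$ with $\sum_\nu\ell_\nu(b)\tau_\nu=\sum_ig_i\tau_i'$. Consequently,
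$$
f=\sum_{i=1}^{17m-1}(g_i+\tau_i')^2+\Big(\sum_\nu\tau_\nu^2-\sum_i\tau_i'^2\Big).
$$
Modulo $2I^2$ the last bracket equals $\tau^2$, where $\tau:=\sum_\nu\tau_\nu+\sum_i\tau_i'$. So the bracket is $\tau^2+2\sum_{j=1}^{2k}\theta_j\theta_j'$ for some $\theta_j'\in I$. By Lemma \ref{six} for $\Z/c\Z$ and the equality $cI=0$, it is a sum of $1+6k$ squares, as required.
\end{proof}

\appendix
\section{Examples of unbounded length}\label{a}

We recall the argument of \cite{cdlr}, so that the proof of Theorem \ref{full} is complete.

\begin{example}\label{ex}
\emph{If $A_0$ is an order in a totally real field, then $p(A_0[x])=+\infty$.}

Let $f\neq0$ be a sum of squares in $A_0[x]$ that is not a sum of $s-1$ squares. For $s=1$ we may take $f=1$. Put $\Delta:=\prod_{j=0}^{\deg f}(x-3j)$. By induction it is enough to show that $1+\Delta^2f$ is not a sum of $s$ squares.

Suppose $1+\Delta^2f=h_1^2+\cdots+h_s^2$. For $0\leq j\leq\deg f$, each $h_i(3j)$ is an algebraic integer whose conjugates all lie in $[-1,1]$. Considering its norm shows that it is $0$ or $\pm1$. Thus $(h_1(3j),\ldots,h_s(3j))$ is a standard basis vector up to sign. These vectors are congruent modulo $3A_0$ for all $j$, so they coincide, and we may assume that they equal $(1,0,\ldots,0)$.

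As $\Delta$ is monic, $h_1=1+\Delta q_1$ and $h_i=\Delta q_i$ for $i\geq2$, where $q_i\in A_0[x]$ and $\deg q_i\leq\frac12\deg f<\deg\Delta$. Substituting gives $2q_1=\Delta(f-\sum_iq_i^2)$. By degrees $q_1=0$, so $f=q_2^2+\cdots+q_s^2$, which is a contradiction.\qed
\end{example}

\end{document}
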